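\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{prop}{Proposition}
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{rema}[prop]{Remark}
\newtheorem{defi}[prop]{Definition}
\newtheorem*{claim}{Claim}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}^{n-1}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\s}{\sigma}
\newcommand{\ka}{\kappa}
\newcommand{\p}{\partial}
\newcommand{\ve}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\numberwithin{equation}{section}

\begin{document}
\title[Prescribed $\sigma_k$ curvature for every $k$]{Entire hypersurfaces of prescribed $\sigma_k$ curvature in Minkowski space for every $k$}
\author{Claude}
\date{Autonomous unpublished manuscript}

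\begin{abstract}
Let $1\le k\le n$, let $\varphi\in C^1(\Sp)$, and let $\psi(X,\nu)$ be a $C^2$ function lying between two positive constants. We construct an entire, $k$-convex, spacelike hypersurface $\M_u\subset\R^{n,1}$ with $\s_k(\ka[\M_u])=\psi(X,\nu)$ and $u(x)-|x|-\varphi(x/|x|)\to0$ at infinity. For $k\ge3$, existence can fail if $\varphi$ is only Lipschitz. The main step is a curvature estimate that holds for all $k$ without any convexity assumption. Its proof also gives the curvature estimate for closed, star-shaped, $k$-convex hypersurfaces in Euclidean space for all $k$.
\end{abstract}
\maketitle

\section{Introduction}
Minkowski space $\R^{n,1}$, $n\ge2$, is $\R^{n+1}$ with the metric
\[ds^2=dx_1^2+\dots+dx_n^2-dx_{n+1}^2.\]
A graph $\M_u=\{X=(x,u(x))\}$ is spacelike when $|Du|<1$. Its upward unit normal $\nu=(Du,1)/\sqrt{1-|Du|^2}$ then takes values in the hyperboloid $\mathbb H^n$. We are concerned with the equation
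\begin{equation}\label{eq}
\s_k(\ka[\M_u])=\psi(X,\nu),
\end{equation}
where $\ka[\M_u]$ is the vector of principal curvatures and $\s_k$ is the $k$-th elementary symmetric polynomial. We look for entire solutions such that
\begin{equation}\label{asym}
u(x)-|x|-\varphi\left(\frac{x}{|x|}\right)\to0\quad\text{uniformly as }|x|\to\infty.
\end{equation}

\begin{defi}
A spacelike $C^2$ function $u$ is admissible, and $\M_u$ is $k$-convex, if $\ka[\M_u]$ lies everywhere in the cone $\Gamma_k=\{\ka\in\R^n:\s_1(\ka)>0,\dots,\s_k(\ka)>0\}$.
\end{defi}

This problem goes back to Treibergs \cite{T} for $k=1$. For $k=n$ it was studied by Li \cite{Li}, Guan--Jian--Schoen \cite{GJS} and Bayard--Schn\"urer \cite{BaSc}. For $k=2$ and $\psi=\psi(X)$ it was solved by Bayard \cite{Ba}, using an estimate of Urbas \cite{U}, and Bayard--Seppi \cite{BaSe} later allowed semicontinuous data. Wang--Xiao \cite{WX} treated constant $\psi$ for all $k$. The closest work is that of Ren--Wang--Xiao \cite{RWX}, who assume $\varphi\in C^2$, $c_2\le\psi\le c_1$ and $\psi_{x_{n+1}}\ge0$. They find a convex solution if $\psi=\psi(\nu)$ or if $\psi^{-1/k}$ is locally strictly convex in $X$, and a $k$-convex solution if $\psi=\psi(X)$ and $k=n-1$ or $n-2$.

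The restriction on $k$ comes from the curvature estimate. The same difficulty occurs in Euclidean space, where Guan--Li--Li \cite[Remark 3.5]{GLL} asked whether a $C^1$ bound implies a curvature bound for $k$-convex solutions with a general $\psi(X,\nu)$. The answer is known to be positive for convex solutions and for $k=2$ by Guan--Ren--Wang \cite{GRW}, for semiconvex solutions (see Lu \cite{Lu} and Zhang \cite{Z}), and for $k=n-1,n-2$ by Ren--Wang \cite{RW1,RW2}. Recently Yan \cite{Yan} reached the range $2k\ge n$, and Yang \cite{Yang} independently reached $2k>n$. To our knowledge the range $3\le k<n/2$ has remained open in both settings.

Our first result removes the restriction on $k$ and all structural conditions on $\psi$.

\begin{theo}\label{main}
Let $1\le k\le n$ and $\varphi\in C^1(\Sp)$. Let $\psi\in C^2(\R^{n+1}\times\mathbb H^n)$ satisfy $c_2\le\psi\le c_1$ for some positive constants $c_1,c_2$. Then \eqref{eq}, \eqref{asym} has an admissible solution $u$, which belongs to $C^{3,\alpha}_{\rm loc}(\R^n)$ for all $\alpha<1$. If $\psi_{x_{n+1}}\ge0$, the admissible solution is unique.
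\end{theo}

\begin{rema}
No growth condition is imposed on the derivatives of $\psi$, and monotonicity is used only for uniqueness. We do not assert that $u$ is convex. By uniqueness, it agrees with the convex solution of \cite{RWX} under the hypotheses made there.
\end{rema}

For $k\ge3$ the hypothesis $\varphi\in C^1$ cannot be weakened to Lipschitz continuity. This contrasts with the case $k=2$ in \cite{BaSe}.

\begin{theo}\label{sharp}
Let $3\le k\le n$ and $c_2>0$. If $b=b(n,k,c_2)$ is large, no entire admissible function with $\s_k(\ka[\M_u])\ge c_2$ satisfies \eqref{asym} with $\varphi(\theta)=-2b\sqrt{1-\theta_1^2}$.
\end{theo}

Theorem \ref{main} rests on the following estimates.

\begin{theo}\label{curv}
Let $2\le k\le n$ and let $\Omega$ be a bounded domain. Let $u\in C^4(\Omega)\cap C^2(\bar\Omega)$ be an admissible solution of \eqref{eq}, with $\psi\in C^2$, $\psi\ge c_2>0$ and $|Du|\le\theta_0<1$.
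\begin{enumerate}
\item[(i)] If $\p\Omega$ is $C^2$ and $|D^2u|\le\Lambda$ on $\p\Omega$, then $|\ka|\le C$ in $\Omega$.
\item[(ii)] If $u\ge s$ on $\p\Omega$ and $d>0$, then $|\ka|\le C$ on $\{u\le s-d\}$.
\end{enumerate}
The constant depends on $n,k,c_2,\theta_0$, $\sup(|x|+|u|)$, and the $C^2$ norm of $\psi$ on the compact set determined by these bounds. In {\rm(i)} it also depends on $\Lambda$ and on a radius for which $\Omega$ satisfies the interior and exterior ball conditions. In {\rm(ii)} it also depends on $d$.
\end{theo}

The same proof answers the question of Guan--Li--Li for closed star-shaped hypersurfaces.

\begin{theo}\label{euc}
Let $2\le k\le n$. Let $M\subset\R^{n+1}$ be a closed, star-shaped, $k$-convex $C^4$ hypersurface of Euclidean space, with outer normal $\nu$, satisfying $\s_k(\ka)=\psi(X,\nu)$. Suppose $|X|\le R$ and $\ip X\nu\ge v_0>0$ on $M$. Suppose also that $\psi\ge c_2>0$ and $\|\psi\|_{C^2}\le\Lambda$ near $\{(X,\nu(X)):X\in M\}$. Then $|\ka|\le C(n,k,R,v_0,c_2,\Lambda)$.
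\end{theo}

The works \cite{RW1,RW2,Yan,Yang} control the third order terms by a concavity inequality for $\s_k$ on essentially the whole cone. We use such an inequality only where $\ka_k,\dots,\ka_n$ are very small. Elsewhere we use a new first order fact, Proposition \ref{flat}: on every ball of a small fixed radius, the normal of a solution stays within $\ve$ of a $k$-dimensional subspace. The squared distance from $\nu$ to this subspace, divided by $\ve^2$, is a bounded function. Under the linearized operator it produces a positive term with the large factor $\ve^{-2}$, and this term absorbs the remaining errors. The radius is found by compactness, so our constants are not explicit.

Section \ref{pre} collects formulas and algebraic lemmas, and Section \ref{gauss} proves Proposition \ref{flat}. We solve the Dirichlet problem in Section \ref{dir} and derive the local estimates in Section \ref{loc}. These two sections contain the proof of Theorem \ref{curv}. Theorems \ref{main} and \ref{sharp} are proved in Section \ref{ent}, and Theorem \ref{euc} in Section \ref{euclid}.

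\section{Preliminaries}\label{pre}
\subsection{Vertical graphs in $\R^{n,1}$}
We write $\ip\cdot\cdot$ for the Lorentzian product. A dot, and $|\cdot|$, refer to the Euclidean one. Let $E=(0,\dots,0,1)$ and $V=-\ip\nu E=(1-|Du|^2)^{-1/2}$. The principal curvatures are the eigenvalues of $h=VD^2u$ with respect to $g=I-Du\otimes Du$. We abbreviate $\s_k[u]=\s_k(\ka[\M_u])$. The following \emph{touching principle} is immediate: if $u-v$ has a local maximum at $x$, $u$ is admissible and $v$ is $C^2$ near $x$, then $v$ is admissible at $x$ and $\s_k[u](x)\le\s_k[v](x)$.

At a given point we use an orthonormal frame $\tau_1,\dots,\tau_n$ of principal directions, with $\ka_1\ge\dots\ge\ka_n$. Subscripts on functions and on $h$ denote covariant derivatives. Then $X_{ij}=h_{ij}\nu$, $\nu_i=\ka_i\tau_i$, the tensor $h_{ijl}$ is symmetric, and
\begin{equation}\label{comm}
h_{11ii}=h_{ii11}+\ka_1\ka_i^2-\ka_1^2\ka_i .
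\end{equation}
Let $(\ka|i)$ and $(\ka|ij)$ denote $\ka$ with the indicated entries deleted, and set
\[F_i=\s_{k-1}(\ka|i),\qquad \F=\sum_iF_i,\qquad P=\sum_iF_i\ka_i^2,\qquad Q=\F\ka_k^2 .\]
The linearized operator of \eqref{eq} is $\cL f=\sum_iF_if_{ii}-d_\nu\psi(\nabla f)$. Differentiating \eqref{eq} gives
\begin{equation}\label{first}
\sum_iF_ih_{iil}=d_X\psi(\tau_l)+\ka_l\,d_\nu\psi(\tau_l).
\end{equation}
Hence, for a constant vector $a$ with tangential part $a^\top=a+\ip\nu a\nu$,
\begin{equation}\label{Lnu}
\ip\nu a_i=\ka_i\ip{\tau_i}a,\qquad \cL\ip\nu a=P\ip\nu a+d_X\psi(a^\top).
\end{equation}
For the restriction of a function $f$ defined on $\R^{n+1}$,
\begin{equation}\label{Lamb}
\cL f=\sum_iF_i\,D^2f(\tau_i,\tau_i)+k\psi\,df(\nu)-d_\nu\psi(\nabla f).
\end{equation}

\subsection{Elementary symmetric functions}
In this subsection $c,C>0$ depend only on $n,k$, and $\ka\in\Gamma_k$ is ordered decreasingly. We use the following standard facts; see \cite{LT,W,HS}. We have $(\ka|i)\in\Gamma_{k-1}$, $\F=(n-k+1)\s_{k-1}$, and
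\begin{equation}\label{std}
\begin{gathered}
\ka_k>0,\qquad \F\ge\ka_1\cdots\ka_{k-1},\qquad \ka_1F_1\ge\tfrac kn\s_k,\\
|\ka_i|\le C\ka_k\ \text{ and }\ F_i\ge c\F\quad\text{for }i\ge k.
\end{gathered}
\end{equation}
The function $\s_k^{1/k}$ is concave on $\Gamma_k$. The quotient $\s_k/\s_{k-1}$ is concave on $\Gamma_{k-1}$. On $\Gamma_k$ this quotient is increasing, it is at most $C\s_k^{1/k}$, and the sum of its partial derivatives is at most $n-k+1$. By \eqref{std}, for distinct indices $i_1,\dots,i_j$ with $j\ge k-1$,
\begin{equation}\label{prod}
|\ka_{i_1}\cdots\ka_{i_j}|\le C\F\ka_k^{\,j-k+1}.
\end{equation}

\begin{lemm}\label{alg}
Let $k\ge2$. Then $|F_p\ka_p^2-\s_k\ka_p|\le CQ$ for all $p$, so that $P\le C(\s_k\ka_1+Q)$. Moreover, $F_p\ka_p^2\ge cQ$ for $p\le k$.
\end{lemm}
\begin{proof}
The first assertion follows from $F_p\ka_p^2-\s_k\ka_p=-\ka_p\s_k(\ka|p)$ and \eqref{prod}. The second holds for $p=k$ by \eqref{std}. Let $p<k$ and write $s_j=\s_j(\ka|pk)$. Expansion and Newton's inequality give
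\[F_pF_k=\s_ks_{k-2}+s_{k-1}^2-s_ks_{k-2}\ge s_{k-1}^2/k,\]
as in \cite{Yang}. Since $(\ka_p-\ka_k)s_{k-1}=\ka_pF_p-\ka_kF_k$, we obtain
\[k\ka_p^2F_pF_k\ge(\ka_pF_p-\ka_kF_k)^2 .\]
If $\ka_pF_p\le\ka_kF_k/2$, this yields $F_p\ka_p^2\ge F_k\ka_k^2/(4k)$. Otherwise $F_p\ka_p^2\ge F_k\ka_k^2/2$, because $\ka_p\ge\ka_k$.
\end{proof}

The next lemma is a variant of the concavity inequalities in \cite{Lu,Z,Yan}. We include a short proof of the form we need.

\begin{lemm}\label{conc}
For $k\ge2$ there are $\delta_0,K>0$, depending only on $n,k$, with the following property. Let $m$ be the multiplicity of $\ka_1$, let $\xi\in\R^n$ satisfy $\xi_p=0$ for $1<p\le m$, and put
\[J=-\sum_{p\ne q}\s_{k-2}(\ka|pq)\xi_p\xi_q+\frac K{\s_k}\Big(\sum_pF_p\xi_p\Big)^2+2\sum_{p>m}\frac{F_p\xi_p^2}{\ka_1-\ka_p}.\]
Then $J\ge0$. If $Q\le\delta_0\s_k\ka_1$, then $\ka_n\ge-\ka_1/3$ and
\[J\ge\Big(1+\frac1{2k}\Big)\frac{F_1\xi_1^2}{\ka_1}.\]
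\end{lemm}
\begin{proof}
Let primes denote derivatives along $\ka+t\xi$ at $t=0$, and put $y=F_1'/F_1$ and $z=\s_k'/\s_k$. In the factorization $\s_k=F_1\cdot(\ka_1+\s_k(\ka|1)/F_1)$, both $F_1^{1/(k-1)}$ and the second factor are positive and concave. Thus
\[z^2-\frac{\s_k''}{\s_k}=-(\log\s_k)''\ge\frac{y^2}{k-1}+(z-y)^2,\]
and so $-\s_k''/\s_k\ge\frac{k+1}ky^2-k(k-1)z^2$. For $K\ge2k^2$ it follows that
\[J\ge\frac{k+1}k\s_ky^2+\frac K2\s_kz^2+2\sum_{p>m}\frac{F_p\xi_p^2}{\ka_1-\ka_p}\ge0.\]
We also have $F_1\xi_1=-\ka_1F_1y+\s_kz-\sum_{p>m}\s_{k-1}(\ka|1p)\xi_p$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{cs}
\frac{F_1\xi_1^2}{\ka_1}\le J\left[\frac k{k+1}\frac{\ka_1F_1}{\s_k}+\frac2K\frac{\s_k}{\ka_1F_1}+\frac C{F_1}\sum_{p>1}\frac{\s_{k-1}(\ka|1p)^2}{F_p}\right].
\end{equation}
For $1<p\le k$, we have $|\s_{k-1}(\ka|1p)|\le CQ/(\ka_1\ka_p)$ by \eqref{prod}, and $F_p\ge cQ/\ka_p^2$ by Lemma \ref{alg}. For $p>k$, we have $|\s_{k-1}(\ka|1p)|\le C\F\ka_k/\ka_1$ and $F_p\ge c\F$. In both cases $\s_{k-1}(\ka|1p)^2/F_p\le CQ/\ka_1^2$.

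Now assume $Q\le\delta_0\s_k\ka_1$. By Lemma \ref{alg}, $\ka_1F_1/\s_k=1+O(\delta_0)$. The bracket in \eqref{cs} is therefore at most $\frac k{k+1}+\frac2K+C\delta_0$, which is less than $\frac{2k}{2k+1}$ for $K$ large and $\delta_0$ small. Finally, $\s_k\le C\F\ka_k$ gives $\ka_k\le C\delta_0\ka_1$, hence $|\ka_n|\le\ka_1/3$ for small $\delta_0$.
\end{proof}

The last lemma serves for the gradient estimates. It holds for $k=1$ as well.

\begin{lemm}\label{mat}
Let $A,B$ be symmetric matrices with eigenvalues in $\Gamma_k$, let $e$ be a unit vector, and let $\ve\ge0$. Suppose that $A(e,e)<0$ and
\[A(\xi+te,\xi+te)\le B(\xi,\xi)+\ve|\xi|^2\quad\text{for all }\xi\in\R^n,\ t\in\R.\]
Then $|A(e,e)|\le C(\s_k(B)^{1/k}+\ve)$.
\end{lemm}
\begin{proof}
We may take $A=\operatorname{diag}(\ka)$. Let $e_i$ be the components of $e$, and put $\mu=\sum_{\ka_i<0}|\ka_i|e_i^2$. Then $|A(e,e)|\le\mu$ and $\sum_i|\ka_i|e_i^2\le2\mu$. The choice $t=A(e,\xi)/\mu$ gives
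\[B+\ve I\ge A':=A+\mu^{-1}Ae\otimes Ae .\]
The added matrix has rank one, so $\s_j(A')=\s_j(\ka)+\mu^{-1}\sum_i\s_{j-1}(\ka|i)\ka_i^2e_i^2$. By \eqref{prod}, $\s_{k-1}(A')\le C\F$. By \eqref{std} and the Cauchy--Schwarz inequality, $\s_k(A')\ge c\F\mu^{-1}\sum_{\ka_i<0}\ka_i^2e_i^2\ge c\F\mu$. Therefore
\[c\mu\le\frac{\s_k}{\s_{k-1}}(A')\le\frac{\s_k}{\s_{k-1}}(B+\ve I)\le C\s_k(B)^{1/k}+C\ve.\qedhere\]
\end{proof}

\section{The Gauss map at small scales}\label{gauss}
By the \emph{data} we mean the quantities on which the constant in Theorem \ref{curv} may depend.

\begin{prop}\label{flat}
Let $u$ be as in Theorem \ref{curv}. For every $\ve>0$ there is $r>0$, depending only on $\ve$ and the data, with the following property. Suppose that $\dist(x_0,\p\Omega)\ge d$ with $x_0\in\Omega$, or that the hypotheses of part {\rm(i)} hold and $x_0\in\bar\Omega$. Then there are orthonormal spacelike vectors $a_1,\dots,a_{n-k+1}\in\R^{n,1}$ such that
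\begin{equation}\label{flateq}
\sum_l\ip\nu{a_l}^2\le\ve^2\quad\text{on }\bar\Omega\cap\bar B_r(x_0).
\end{equation}
\end{prop}
\begin{proof}
It suffices to prove, for every $\ve$, that $Du(\bar\Omega\cap\bar B_r(x_0))$ lies within $\ve$ of an affine subspace $\Pi\subset\R^n$ of dimension $k-1$. Indeed, for small $\ve$ the subspace $\Pi$ meets $\{|p|\le(1+\theta_0)/2\}$. The vectors $(p,1)$, $p\in\Pi$, then span a timelike subspace of dimension $k$. An orthonormal basis of its orthogonal complement has Euclidean lengths bounded in terms of $\theta_0$, and it satisfies \eqref{flateq} with $C\ve$ in place of $\ve$.

Suppose the assertion fails for some $\ve$. Then for each $j\ge2$ it fails with $r=j^{-2j-1}$ for some solution $u_j$, on a domain $\Omega_j$, at a point $x_j$, with the same data for all $j$. We pass to subsequences freely.

\textbf{Step 1. Choice of a scale.} Let $\G_j(r)=Du_j(\bar\Omega_j\cap\bar B_r(x_j))$. The quantity $I_j(r)=\int_{B_1}\dist(p,\G_j(r))\,dp$ is monotone in $r$ and bounded independently of $j$. Hence there is $\rho_j\in\{j^{-2},j^{-4},\dots,j^{-2j}\}$ with $I_j(\rho_j/j)-I_j(j\rho_j)\le C/j$. It follows that $\G_j(\rho_j/j)$ and $\G_j(j\rho_j)$ converge in the Hausdorff distance to the same compact set $\G\subset\bar B_{\theta_0}$. By assumption, $\G$ is not contained in an affine subspace of dimension $k-1$.

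Translate $(x_j,u_j(x_j))$ to the origin and dilate by $1/\rho_j$. We keep the names $u_j,\Omega_j$, and write $\Sigma_j$ for the graph over $\bar\Omega_j$. The new right hand sides $\psi_j$ and their first derivatives tend uniformly to zero. Moreover,
\begin{equation}\label{same}
Du_j(\bar\Omega_j\cap\bar B_{1/j})\to\G\quad\text{and}\quad Du_j(\bar\Omega_j\cap\bar B_j)\to\G .
\end{equation}
There are two cases. In the \emph{interior case}, $\dist(0,\p\Omega_j)\to\infty$. In the \emph{boundary case} this distance is bounded, which happens only under the hypotheses of (i). The bound for $D^2u$ on the boundary then shows that, on bounded parts of $\p\Omega_j$, the gradients $Du_j$ converge uniformly to a constant $p_b\in\G$. By the exterior ball condition, there is also a fixed half-space $\{x\cdot\mathbf n\ge-C\}$ that contains any given bounded part of $\Omega_j$ for large $j$.

\textbf{Step 2. Rays in the limit.} Let $\ell(x)=\max_{p\in\G}p\cdot x$.
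\begin{claim}
Let $e\in\Sp$ and $a_0=(e,\ell(e))$. In the boundary case, assume $p_b\cdot e<\ell(e)$. Then $\dist(t_0a_0,\Sigma_j)\to0$ for every $t_0>0$.
\end{claim}
If not, we may assume that a closed Euclidean ball of radius $\rho$ about $t_0a_0$ misses every $\Sigma_j$. We use a barrier of Hopf type. Decompose $X=ta_0+X^\perp$ orthogonally in the Euclidean sense, and put
\[f=\frac{t+t_0}{2t_0}-\frac{|X^\perp|^2}{\rho^2},\qquad D=\{f\ge0,\ t\le t_0\}.\]
The set $D$ is compact, and its face $\{t=t_0\}$ misses $\Sigma_j$. We have $f\le1$ on $D$, $f(0)=1/2$, and $df(a_0)=1/(2t_0)$ everywhere. Let $\alpha$ be large and $\mu>0$ small. The constants $c,C$ below do not depend on $\alpha,\mu,j$. Set
\[a=a_0-\mu E,\qquad q=\ip\nu a=\frac{Du_j\cdot e-\ell(e)+\mu}{\sqrt{1-|Du_j|^2}}.\]
Regard $q$ as a function of the gradient, and let $q_*$ be its maximum over $\G$. Then $\mu\le q_*\le C\mu$. By \eqref{same}, $q\le q_*+o(1)$ on $\Sigma_j\cap D$, and there are points $X_j\in\Sigma_j$ with $X_j\to0$ and $q(X_j)\to q_*$.

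Consider on $\Sigma_j\cap D$ the test function
\[\phi=q+\eta(e^{\alpha f}-1),\qquad\eta=\tfrac12\mu e^{-\alpha}.\]
Since $\phi(X_j)\to q_*+\eta(e^{\alpha/2}-1)$, for large $j$ the maximum of $\phi$ exceeds $q_*$ and is not attained on $\{f=0\}$. At a maximum point we have $\mu/2\le q\le C\mu$. In the boundary case we take $\mu<\ell(e)-p_b\cdot e$, so that $q<0$ on $\p\Sigma_j\cap D$ for large $j$. Thus the maximum point is interior in both cases.

At this point $a^\top=a_0+O(\mu)$. For small $\mu$ we therefore have
\[\sum_i\ip{\tau_i}af_i=df(a^\top)\ge\frac1{4t_0}.\]
So there is an index $i$ with $\ip{\tau_i}af_i\ge c$, and hence $|f_i|\ge c$. The equation $\phi_i=0$ reads $\ka_i\ip{\tau_i}a=-\eta\alpha e^{\alpha f}f_i$, which gives $\ka_i\le-c\eta\alpha$. By \eqref{std},
\[F_i\ge c\F,\qquad \F\ge c(\eta\alpha)^{k-1}.\]
Using \eqref{Lnu}, \eqref{Lamb} and $q>0$, we obtain
\[0\ge\cL\phi\ge Pq+\eta\alpha e^{\alpha f}(c\alpha-C)\F-o(1)\ge\eta\alpha(c\alpha-C)\F-o(1),\]
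where we have fixed $\alpha>C/c$. Letting $j\to\infty$ gives a contradiction, and the Claim is proved.

\textbf{Step 3. Conclusion.} In the boundary case, let $e\cdot\mathbf n<0$. For large $t_0$ the point $t_0a_0$ stays away from $\Sigma_j$, so the Claim forces $\ell(e)=p_b\cdot e$. Thus $(p-p_b)\cdot e\le0$ whenever $p\in\G$ and $e\cdot\mathbf n<0$. Hence $\G$ lies on the line $p_b+\R\mathbf n$, which is impossible because $k\ge2$.

In the interior case, the Claim shows that $u_j\to\ell$ locally uniformly in $\R^n$. The convex hull of $\G$ contains a $k$-dimensional disc, with center $p_0$ say. If $\pi$ is the orthogonal projection onto the direction space of the disc, then $\ell(x)\ge p_0\cdot x+c|\pi x|$. Let
\[v(x)=p_0\cdot x+|\pi x|^2-\beta|x-\pi x|^2 .\]
For $\beta=0$, the graph of $v$ has $k$ positive and $n-k$ zero principal curvatures at the origin. So we can fix $\beta>0$ such that $v$ is admissible near $0$. The function $v-\ell$ has a strict local maximum at $0$, so $v-u_j$ has local maxima at points tending to $0$. At these points the touching principle gives $\psi_j\ge\s_k[v]\ge c>0$. This contradicts $\psi_j\to0$.
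\end{proof}

\section{The Dirichlet problem}\label{dir}
In this section we solve
\begin{equation}\label{DP}
\s_k[u]=\psi(X,\nu)\ \text{ in }\Omega,\qquad u=s\ \text{ on }\p\Omega,
\end{equation}
where $s$ is a constant and $\Omega$ is a smooth bounded domain whose boundary has positive principal curvatures. We assume that $c_2\le\psi\le c_1$, and that $\psi=c_1$ when $x$ lies in a fixed neighborhood of $\p\Omega$. This is enough for Theorem \ref{main}.

Fix $R_1,R_2>0$ with $\binom nkR_1^{-k}>c_1$ and $\binom nkR_2^{-k}<c_2$. The hyperboloid
\[H^R_{a,b}(x)=b+\sqrt{R^2+|x-a|^2}\]
has all principal curvatures equal to $1/R$. By the touching principle, for any admissible $u$ with $c_2\le\s_k[u]\le c_1$,
\begin{equation}\label{hyp}
H^{R_1}_{a,b}-u\ \text{ and }\ u-H^{R_2}_{a,b}\ \text{ have no interior local maximum.}
\end{equation}

\subsection{$C^1$ estimate}
We use the doubling of variables of Ishii--Lions \cite{IL}, which avoids differentiating $\psi$. That a negative curvature supplies ellipticity is familiar from the gradient estimates of \cite{K,CW}. The parameter $\gamma$ below will be needed in Section \ref{loc}.

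\begin{lemm}\label{two}
Let $u$ be admissible on a convex open set, with $\s_k[u]\le c_1$. Let $0<\delta\le1/4$, $r_1>0$, $\gamma\ge0$, and
\[\Phi(x,y)=u(y)-u(x)-\omega(|y-x|)-\gamma|x-x_0|^2,\qquad\omega(r)=(1-\delta)r-\frac{\delta r^2}{2r_1}.\]
Suppose $\Phi$ has a positive local maximum at a point $(x,y)$ with $|y-x|\le r_1$ and $\gamma|x-x_0|\le\delta/8$. Then
\[\frac1{r_1}\le C(n,k)\Big(c_1^{1/k}\sqrt\delta+\frac\gamma\delta\Big).\]
\end{lemm}
\begin{proof}
Let $r=|y-x|>0$ and $e=(y-x)/r$. Note that $1-2\delta\le\omega'\le1-\delta$ on $[0,r_1]$. The gradients at $y$ and $x$ are $p=\omega'e$ and $p'=p-2\gamma(x-x_0)$. Thus $\delta\le1-|p|^2\le4\delta$, $|p-p'|\le\delta/4$, and $1-|p'|^2\le5\delta$. Since $\Phi>0$ and $u(y)-u(x)\le r$, we have $\gamma|x-x_0|^2\le2\delta r$. Hence
\[|p-p'|^2\le8\gamma\delta r.\]

Let $g=I-p\otimes p$ and $g'=I-p'\otimes p'$. Then $|\xi|^2\le|\xi|_g^2/\delta$, so
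\[|(g'-g)(\xi,\xi)|\le2\delta^{-1}|p-p'|\,|\xi|_g^2\le\tfrac12|\xi|_g^2 .\]
The positive $g$-self-adjoint map $O$ with $|O\xi|_g=|\xi|_{g'}$ therefore satisfies $|O\xi-\xi|_g\le2\delta^{-1}|p-p'|\,|\xi|_g$.

Let $\perp$ denote the Euclidean projection onto $e^\perp$. The second derivative test gives, for all $\xi,\eta$,
\[D^2u(y)(\eta,\eta)\le D^2u(x)(\xi,\xi)+\omega''\,((\eta-\xi)\cdot e)^2+\frac{\omega'}r|(\eta-\xi)^\perp|^2+2\gamma|\xi|^2.\]
Taking $\xi=0$ and $\eta=e$, we find $D^2u(y)(e,e)\le-\delta/r_1\le-|e|_g^2/(4r_1)$. Next take $\eta=O\xi+te$. Since $\omega''<0$ and $|v^\perp|\le|v|_g$ for every $v$, we get
\[D^2u(y)(O\xi+te,O\xi+te)\le D^2u(x)(\xi,\xi)+\frac{68\gamma}\delta|O\xi|_g^2 .\]
We apply Lemma \ref{mat} in a $g$-orthonormal basis, with $A=D^2u(y)$ and $B=D^2u(x)(O^{-1}\cdot,O^{-1}\cdot)$. Their eigenvalues are $\ka(y)/V(y)$ and $\ka(x)/V(x)$. In particular $\s_k(B)^{1/k}\le c_1^{1/k}\sqrt{5\delta}$, and the lemma follows.
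\end{proof}

\begin{lemm}\label{C1}
An admissible solution $u\in C^2(\bar\Omega)$ of \eqref{DP} satisfies $|Du|\le\theta_0<1$ in $\Omega$ and $|Du|\ge c>0$ on $\p\Omega$. The constants depend only on $n,k,c_1,c_2,\Omega$.
\end{lemm}
\begin{proof}
Since $\s_1[u]>0$, we have $u\le s$. At each boundary point there are an enclosing and an interior tangent ball, of uniform radii. On them we use \eqref{hyp}, with hyperboloids equal to $s$ on the corresponding sphere. This gives $|u-s|\le\theta_1\dist(\cdot,\p\Omega)$ for some $\theta_1<1$, and $|Du|\ge c$ on $\p\Omega$.

Take $\gamma=0$, $r_1=\diam\Omega$ and $2\delta\le1-\theta_1$ in Lemma \ref{two}. Then $\Phi\le0$ if $x$ or $y$ lies on $\p\Omega$. For small $\delta$ the lemma excludes a positive interior maximum. Hence $\Phi\le0$, and $|Du|\le1-\delta$.
\end{proof}

\subsection{$C^2$ boundary estimate}
We use infinitesimal isometries, following \cite{CNS5} and \cite{RWX}.

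\begin{lemm}\label{bd}
An admissible solution $u\in C^3(\bar\Omega)$ of \eqref{DP} satisfies $|D^2u|\le C$ on $\p\Omega$. The constant depends only on $n,k,c_1,c_2,\Omega$ and the neighborhood in which $\psi=c_1$.
\end{lemm}
\begin{proof}
In this proof subscripts on $u$ are ordinary derivatives. Take $s=0$. Place the boundary point at the origin, with $\p\Omega$ given by $x_n=\frac12\sum_{\alpha<n}\lambda_\alpha x_\alpha^2+O(|x'|^3)$ and $\Omega\subset\{x_n>0\}$. Then $u_{\alpha\beta}(0)=|Du(0)|\lambda_\alpha\delta_{\alpha\beta}$ for $\alpha,\beta<n$.

Fix $b>0$ so small that $\psi=c_1$ over $\Omega_b=\Omega\cap\{x_n<b\}$. There $\cL\ip Y\nu=P\ip Y\nu$ for every Killing field $Y$ of $\R^{n,1}$, and in particular $\cL V=PV$. The quotients $\ip Y\nu/V$ therefore solve one linear elliptic equation without zeroth order term. Among them are
\[T_\alpha=u_\alpha+\lambda_\alpha(x_\alpha u_n-x_nu_\alpha)\qquad\text{and}\qquad W=x_n-uu_n .\]
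Since $|u|\le\theta_0x_n$, we have $W\ge(1-\theta_0^2)x_n$. On $\p\Omega$ we have $|T_\alpha|\le C|x'|^2\le Cx_n$ near the origin, and $T_\alpha$ is bounded. So $|T_\alpha|\le CW$ on $\p\Omega_b$, and hence in $\Omega_b$ by the maximum principle. Both functions vanish at $0$, which gives $|u_{\alpha n}(0)|\le C$.

At the origin the equation now reads $V^3u_{nn}\,\s_{k-1}(Vu_{\alpha\beta})=c_1+O(1)$. The coefficient of $u_{nn}$ is bounded below by Lemma \ref{C1}, so $|u_{nn}(0)|\le C$.
\end{proof}

\subsection{$C^2$ global estimate}
Here $u$, $\Omega$ and $\psi$ are as in Theorem \ref{curv}. We carry a cutoff $\zeta$ through the computation, so that it also yields the local estimate. The choice $\zeta\equiv1$ proves Theorem \ref{curv}(i), because $|\ka|\le C\ka_1$.

\begin{lemm}\label{C2}
Suppose either that $\zeta\equiv1$ and the hypotheses of Theorem \ref{curv}{\rm(i)} hold, or that $\zeta=s-u$ and $\{\zeta>0\}$ has distance at least $d$ from $\p\Omega$. Then $\zeta^\beta\ka_1\le C$ on $U=\{\zeta>0\}$, where $\beta$ and $C$ depend only on the data.
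\end{lemm}
\begin{proof}
We will choose $N$, $\ve$ and $\beta$, in this order. Constants $c,C$ depend only on the data. Constants $C'$ may also depend on $N,\ve,\beta$. Note that $\zeta\le C$, since $U\subset\Omega$ and $|Du|<1$.

\textbf{The test function.} Let $r$ be the radius given by Proposition \ref{flat} for $\ve$. Cover $\bar U$ by finitely many balls $B_{r/2}(x_\alpha)$ with $x_\alpha\in\bar U$. For each $\alpha$ take the vectors $a_l$ of \eqref{flateq}. On $\bar U\cap\bar B_r(x_\alpha)$ define
\[\Theta=\frac1{8\ve^2}\sum_l\ip\nu{a_l}^2\in[0,\tfrac18],\qquad w=\frac{2|x|^2-|x-x_\alpha|^2}{r^2},\]
\[\phi_\alpha=\log\ka_1+\beta\log\zeta+NV+\Theta+w .\]
Maximize $\phi_\alpha(x)$ over both $\alpha$ and $x$. The quantity $\Theta-|x-x_\alpha|^2/r^2$ is at most $-7/8$ where $|x-x_\alpha|=r$. At the same point it is at least $-1/4$ for some other index. So the maximum is attained with $|x-x_\alpha|<r$.

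It suffices to bound $\zeta\ka_1$ at this point, as we will have $\beta\ge1$. We may thus assume that the point lies in $\Omega$ and that $\ka_1\ge1$ there. Put $z=\log\zeta$, and define a $C^2$ function $b$ near the point by
\begin{equation}\label{const}
b+\beta z+NV+\Theta+w=\max\phi_\alpha .
\end{equation}
Then $e^b\ge\ka_1$, with equality at the point, where all computations below take place.

\textbf{The largest curvature.} Let $m$ be the multiplicity of $\ka_1$. By \cite[Lemma 5]{BCD}, applied to $-h$, we have $h_{pqi}=\ka_1b_i\delta_{pq}$ for $p,q\le m$, and
\[(e^b)_{ii}\ge h_{11ii}+2\sum_{p>m}\frac{h_{1pi}^2}{\ka_1-\ka_p}.\]
By the symmetry of $h_{ijl}$, it follows that $b_p=0$ and $h_{pp1}=0$ for $1<p\le m$. Differentiating \eqref{eq} twice gives
\[\sum_iF_ih_{ii11}\ge\sum_{p\ne q}\s_{k-2}(\ka|pq)\big(h_{pq1}^2-h_{pp1}h_{qq1}\big)+\ka_1\,d_\nu\psi(\nabla b)-C\ka_1^2 .\]
By \eqref{first}, $|\sum_pF_ph_{pp1}|\le C\ka_1$. We combine these relations with \eqref{comm} and the identity $\s_{k-2}(\ka|1p)=(F_p-F_1)/(\ka_1-\ka_p)$. The result is
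\begin{equation}\label{Lb}
\cL b\ge-C_0\ka_1+\frac J{\ka_1}-F_1b_1^2+\sum_{p>m}\frac{\ka_1+\ka_p}{\ka_1-\ka_p}F_pb_p^2 .
\end{equation}
Here $J$ is the form of Lemma \ref{conc} at $\xi_p=h_{pp1}$, and $C_0$ depends only on the data.

Call an index $i\ge2$ \emph{good} if $\ka_i\ge-\ka_1/3$, and call the index $1$ good if $Q\le\delta_0\s_k\ka_1$. The other indices are \emph{bad}. By Lemma \ref{conc} and \eqref{Lb},
\begin{equation}\label{Lb2}
\cL b\ge-C_0\ka_1+\frac1{2k}\sum_{\rm good}F_ib_i^2-\sum_{\rm bad}F_ib_i^2 .
\end{equation}
Every bad index has $|\ka_i|\ge\ka_1/3$. Lemma \ref{conc} also shows that bad indices exist only if $Q>\delta_0\s_k\ka_1$. Hence, by Lemma \ref{alg},
\begin{equation}\label{PQ}
P\le CQ\quad\text{if there is a bad index.}
\end{equation}

\textbf{The remaining terms.} Set
\[S=\frac1{\ve^2}\sum_{i,l}F_i\ka_i^2\ip{\tau_i}{a_l}^2 .\]
By \eqref{Lnu} and \eqref{flateq},
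\begin{equation}\label{LTheta}
\cL\Theta\ge\frac S4-C',\qquad\sum_iF_i\Theta_i^2\le\frac S{16}.
\end{equation}
The span of the $a_l$ has dimension $n-k+1$, so it contains a unit vector $a$ orthogonal to $\tau_{k+1},\dots,\tau_n$. For this vector,
\[\sum_{i\le k}\sum_l\ip{\tau_i}{a_l}^2\ge\sum_{i\le k}\ip{\tau_i}a^2=1+\ip\nu a^2\ge1 .\]
Lemma \ref{alg} now gives the key inequality
\begin{equation}\label{key}
S\ge c\,\ve^{-2}Q .
\end{equation}
Further, \eqref{Lnu} and \eqref{Lamb} yield
\[\cL V\ge P-C,\qquad\sum_iF_iV_i^2\le CP,\qquad\cL w\ge\frac{2\F}{r^2}-C',\qquad|\nabla w|\le\frac C{r^2},\]
as well as $|\nabla\zeta|+|\cL\zeta|\le C$. Since $P\ge F_1\ka_1^2\ge\frac kn c_2\ka_1$, we can fix $N$ such that $NP-C_0\ka_1\ge2P$. Applying $\cL$ to \eqref{const}, we obtain
\begin{equation}\label{mainineq}
0\ge2P+\frac S4+\frac{2\F}{r^2}-\frac{C'}\zeta+\sum_{\rm good}F_i\Big(\frac{b_i^2}{2k}-\beta z_i^2\Big)-\sum_{\rm bad}F_i\big(b_i^2+\beta z_i^2\big).
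\end{equation}

\textbf{Bad indices.} By \eqref{const}, $b_i^2+\beta z_i^2\le2\Theta_i^2+4N^2V_i^2+C'/\zeta^2$. For bad $i$ we also have $F_i\le9P/\ka_1^2$. If there is a bad index, then $P\le C\ve^2S$ by \eqref{PQ} and \eqref{key}. Therefore
\[\sum_{\rm bad}F_i(b_i^2+\beta z_i^2)\le\frac S8+CN^2\ve^2S+\frac{C'P}{(\zeta\ka_1)^2}.\]
We fix $\ve$ such that $CN^2\ve^2\le1/16$. This also fixes $r$.

\textbf{Good indices.} By \eqref{const}, $\beta z_i^2\le\frac4\beta(b_i^2+N^2V_i^2+\Theta_i^2+w_i^2)$. We fix $\beta$ so large that
\[\beta\sum_{\rm good}F_iz_i^2\le\frac1{2k}\sum_{\rm good}F_ib_i^2+P+\frac S{16}+\frac{2\F}{r^2}.\]

Inserting the last two estimates into \eqref{mainineq} leaves
\[0\ge P\Big(1-\frac{C'}{(\zeta\ka_1)^2}\Big)-\frac{C'}\zeta .\]
Since $P\ge c\ka_1$, this gives $\zeta\ka_1\le C'$.
\end{proof}

\subsection{Solvability}
\begin{prop}\label{solve}
Let $1\le k\le n$, and let $\psi$ be smooth and satisfy the assumptions stated after \eqref{DP}. Then \eqref{DP} has an admissible solution in $C^\infty(\bar\Omega)$.
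\end{prop}
\begin{proof}
For $k\ge2$, Lemmas \ref{C1}, \ref{bd} and \ref{C2} bound admissible $C^4$ solutions in $C^2(\bar\Omega)$, with $|Du|\le\theta_0<1$. The equation is then uniformly elliptic, and $\s_k^{1/k}$ is concave. The Evans--Krylov estimates up to the boundary and Schauder theory \cite{GT} bound the solutions in $C^{4,\alpha}(\bar\Omega)$, provided $\psi\in C^{2,\alpha}$. For $k=1$ the same bound follows from Lemma \ref{C1} and quasilinear theory \cite{GT}.

If $\psi=f(x)$, the solution is unique, and the linearized operator is invertible because it has no zeroth order term. We use the continuity method twice. First take $f\equiv c_1$ and the domains $(1-t)B_1+t\Omega$, starting from a hyperboloid over $B_1$. Then take the right hand sides $(1-t)c_1+tf$ on $\Omega$. This solves \eqref{DP} for every $f\in C^{2,\alpha}(\bar\Omega)$ that satisfies our assumptions.

For general $\psi$, let
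\[\mathcal O=\{v\in C^{3,\alpha}(\bar\Omega):\|v\|_{C^{3,\alpha}}<R,\ \sup|Dv|<(1+\theta_0)/2\}.\]
For $v\in\bar{\mathcal O}$ and $t\in[0,1]$, let $T_tv$ be the solution with $f=(1-t)c_1+t\psi$, where $\psi$ is evaluated along $\M_v$. This defines a compact continuous homotopy, and $T_0$ is constant. A fixed point of $T_t$ solves \eqref{DP} with right hand side $(1-t)c_1+t\psi(X,\nu)$. So for large $R$ all fixed points lie in $\mathcal O$. The Leray--Schauder degree of $I-T_1$ is therefore $1$. Hence $T_1$ has a fixed point, which is smooth by Schauder theory.
\end{proof}

\section{The local estimates}\label{loc}
\subsection{Local $C^1$ estimate}
The next lemma turns spacelikeness at one fixed scale into a pointwise bound. It uses only an upper bound for $\s_k[u]$.

\begin{lemm}\label{locC1}
There is $r_1=r_1(n,k,c_1)\in(0,1/16]$ with the following property. Let $u$ be admissible in $B_2(x_0)$ with $\s_k[u]\le c_1$, and let $0<\delta\le1/4$. If
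\[u(y)-u(x)\le(1-2\delta)r_1\quad\text{whenever }|x-x_0|\le1\text{ and }|y-x|=r_1,\]
then $|Du(x_0)|\le1-\delta$.
\end{lemm}
\begin{proof}
Consider the function $\Phi$ of Lemma \ref{two} with $\gamma=2\delta r_1$, on the set where $|x-x_0|\le1$ and $|y-x|\le r_1$. Since $\omega(r)\ge(1-2\delta)r$ for $r\le r_1$, we have $\Phi\le0$ if $|y-x|=r_1$ or $|x-x_0|=1$. A positive maximum would thus give $1/r_1\le C(c_1^{1/k}+2r_1)$, which is false for small $r_1$. Hence $\Phi(x_0,\cdot)\le0$, and the conclusion follows.
\end{proof}

\subsection{The Pogorelov type local $C^2$ estimate}
\begin{proof}[Proof of Theorem \ref{curv}(ii)]
Since $|Du|<1$ and $u\ge s$ on $\p\Omega$, the set $\{u<s-d/2\}$ has distance at least $d/2$ from $\p\Omega$. Lemma \ref{C2} gives $(s-d/2-u)^\beta\ka_1\le C$ on this set. In particular $\ka_1\le C(2/d)^\beta$ on $\{u\le s-d\}$.
\end{proof}

\section{The prescribed curvature problem}\label{ent}
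\subsection{Proof of Theorem \ref{main}}
Choose smooth functions $\varphi_j\to\varphi$ uniformly on $\Sp$. Choose $s_j\to\infty$ so large that
\[\Omega_j=\{x:|x|<s_j-\varphi_j(x/|x|)\}\]
has a boundary with positive principal curvatures. Choose smooth $\psi_j\to\psi$ in $C^2_{\rm loc}$, with $c_2\le\psi_j\le c_1$ and $\psi_j=c_1$ for $x$ near $\p\Omega_j$. Proposition \ref{solve} gives admissible solutions $u_j$ of $\s_k[u_j]=\psi_j$ in $\Omega_j$, with $u_j=s_j$ on $\p\Omega_j$.

\textbf{Barriers.} As in \cite{T}, we compare with hyperboloids. With $\theta=x/|x|$, we have $H^R_{a,b}(x)=|x|+b-a\cdot\theta+o(1)$ at infinity. So \eqref{hyp} shows that, for fixed $(a,b)$ and large $j$,
\begin{equation}\label{bar}
\begin{aligned}
u_j&\ge H^{R_1}_{a,b}&&\text{if }b-a\cdot\theta<\varphi(\theta)\text{ on }\Sp,\\
u_j&\le H^{R_2}_{a,b}&&\text{if }b-a\cdot\theta>\varphi(\theta)\text{ on }\Sp.
\end{aligned}
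\end{equation}
A subsequence of $u_j$ therefore converges locally uniformly to a $1$-Lipschitz function $u$ on $\R^n$, which also satisfies \eqref{bar}. Given $e\in\Sp$ and $\ve>0$, for large $L$ the two affine functions $\varphi(e)\pm(\ve+L(1-e\cdot\theta))$ lie strictly above and below $\varphi$. By the compactness of $\Sp$, \eqref{bar} implies \eqref{asym}.

\textbf{The limit contains no future light ray.} Suppose that $u(x_0+te)=u(x_0)+t$ for all $t\ge0$, where $|e|=1$. By \eqref{asym},
\[\tilde\varphi(\theta):=\varphi(\theta)+x_0\cdot\theta-u(x_0)=\lim_{t\to\infty}\big(u(x_0+t\theta)-u(x_0)-t\big)\le0,\]
with equality at $\theta=e$. As $\varphi$ is differentiable, $\tilde\varphi(\theta)=o(|\theta-e|)$. For $L\ge R_1$ put
\[a=x_0-Le,\qquad b=u(x_0)-L-\frac{R_1^2}{4L}.\]
Then
\[\varphi(\theta)-(b-a\cdot\theta)=\tilde\varphi(\theta)+\frac{R_1^2}{4L}+\frac L2|\theta-e|^2 .\]
The sum of the last two terms is positive and at least $R_1|\theta-e|/\sqrt2$. So the right hand side is positive on a neighborhood of $e$ that does not depend on $L$. For large $L$ it is positive on all of $\Sp$. Now \eqref{bar} gives
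\[u(x_0)\ge b+\sqrt{R_1^2+L^2}>u(x_0),\]
a contradiction.

\textbf{The limit contains no light segment.} This step follows Bartnik--Simon \cite{BS}. Fix $x_0\ne x_1$. There is $R>|x_1-x_0|$ such that $u<u(x_0)+R$ on $\p B_R(x_0)$. Otherwise the graph would contain arbitrarily long future light segments starting over $x_0$, and hence a ray. Let
\[w_A(r)=\int_0^r\frac{A\,dt}{\sqrt{A^2+t^{2n}}}.\]
For $r=|x-x_0|>0$ this function is spacelike, with $\s_1[w_A]=-Ar^{-n-1}<0$. Moreover $w_A(R)\to R$ as $A\to\infty$. Fix $A$ large. For large $j$, the function $u_j-u_j(x_0)-w_A$ is nonpositive on $\p B_R(x_0)$ and at $x_0$. By the touching principle it is nonpositive in $B_R(x_0)$. Hence
\begin{equation}\label{acausal}
u(x_1)-u(x_0)\le w_A(|x_1-x_0|)<|x_1-x_0|.
\end{equation}

\textbf{Convergence.} By \eqref{acausal} and compactness, for every ball $B$ there is $\delta>0$ such that Lemma \ref{locC1} applies to $u_j$ at all points of $\bar B$ for large $j$. Thus $|Du_j|\le1-\delta$ in $B$. Given $s$, the lower barrier $H^{R_1}_{0,b}$ with $b<\min\varphi$ provides a ball $B$ such that, for large $j$, $u_j>s$ on $\Omega_j\setminus B$. For $k\ge2$, Theorem \ref{curv}(ii) then bounds the curvatures of $\M_{u_j}$ on $\{u_j\le s-1\}$, uniformly in $j$. As $s$ is arbitrary, the Evans--Krylov and Schauder estimates bound $u_j$ in $C^{3,\alpha}_{\rm loc}$. For $k=1$ this bound follows from quasilinear theory. So $u\in C^{3,\alpha}_{\rm loc}(\R^n)$ is an admissible solution of \eqref{eq}, \eqref{asym}.

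\textbf{Uniqueness.} Let $\psi_{x_{n+1}}\ge0$, and let $u,v$ be admissible solutions with $\sup(u-v)>0$. By \eqref{asym} the supremum is attained on a compact set. At a point of this set $Du=Dv$. Since the cone of admissible Hessians is convex, the functions $tu+(1-t)v$, $0\le t\le1$, are admissible near that point. There $u-v$ solves a linear elliptic equation whose zeroth order coefficient is nonpositive. By the strong maximum principle the set is also open, which is impossible. \qed

\subsection{Proof of Theorem \ref{sharp}}
We use a singular barrier of Pogorelov type. A related obstruction for the Gauss curvature appears in \cite{BF}. Write $x=(x_1,y)$, $r=|y|$ and $z=\sqrt{1+r^2}$. Put
\[\rho(r)=\frac{(z-1)^2}z,\qquad U(x)=\sqrt{x_1^2+\rho(r)^2}.\]
Then $\rho'=r^3/z^3$ and $\rho''=3r^2/z^5$. For $r>0$ the function $U$ is smooth and spacelike. With $W=\sqrt{1-\rho'^2}$, its principal curvatures are
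\[\frac1{\rho W},\qquad\frac{\rho''}{W^3},\qquad\frac{\rho'}{rW}\quad(n-2\text{ times}).\]
They all tend to $1/\sqrt3$ as $r\to\infty$. As $r\to0$, the first is $O(r^{-4})$ and the others are $O(r^2)$. So $\s_k[U]=O(r^{2k-6})$ near $r=0$, and $\s_k[U]$ is bounded on $\{r>0\}$ because $k\ge3$. For large $b$, the function $U_b(x)=bU(x/b)$ thus has $\s_k[U_b]<c_2$ on $\{r>0\}$. Since $\rho^2=r^2-4r+O(1)$, it satisfies \eqref{asym} with $\varphi=-2b\sqrt{1-\theta_1^2}$.

Suppose that $u$ is entire and admissible, has the same asymptotics, and satisfies $\s_k[u]\ge c_2$. We claim that $u\le U_b$. If not, $u-U_b$ has a positive maximum at some point $(x_1,y)$. The case $y\ne0$ contradicts the touching principle. The case $y=0$, $x_1\ne0$ contradicts $|Du|<1$, because $U_b(x_1,0)=|x_1|$. At the origin, $U_b(0,y)=O(|y|^4)$ forces $D^2u(0)\le0$ on the hyperplane $\{x_1=0\}$. Then at most one principal curvature is positive, contrary to $\ka_k>0$.

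Hence $u(0)\le U_b(0)=0$. But $u(t,0)-t$ decreases strictly to $\varphi(1,0,\dots,0)=0$ as $t\to\infty$, so $u(0)>0$. This is a contradiction. \qed

\section{Closed hypersurfaces in Euclidean space}\label{euclid}
We prove Theorem \ref{euc} by listing the changes in Proposition \ref{flat} and Lemma \ref{C2}. Now $\ip\cdot\cdot$ is the Euclidean product, $X_{ij}=-h_{ij}\nu$, $\nu_i=\ka_i\tau_i$, and $a^\top=a-\ip\nu a\nu$. The cubic terms in \eqref{comm} and the term $k\psi\,df(\nu)$ in \eqref{Lamb} change sign. With $v=\ip X\nu$, we have $v_i=\ka_i\ip X{\tau_i}$ and
\begin{equation}\label{Leuc}
\cL\ip\nu a=-P\ip\nu a+d_X\psi(a^\top),\qquad\cL v=-Pv+k\psi+d_X\psi(X^\top).
\end{equation}

\textbf{The Gauss map.} If $X,X_0\in M$ and $|X-X_0|\le v_0/2$, then $\ip{\nu(X)}{X_0}\ge v_0/2$. So in a ball of uniform radius about $X_0$, the hypersurface is the graph of a function $u$ with uniformly bounded gradient, and $\nu=(Du,-1)/\sqrt{1+|Du|^2}$.

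We repeat the interior case of Proposition \ref{flat} for these graphs. In Step 1 we integrate over a ball that contains all the gradients. In Step 2 we take $a=a_0+\mu E$, so that
\[q=\ip\nu a=\frac{Du_j\cdot e-\ell(e)-\mu}{\sqrt{1+|Du_j|^2}},\qquad-\mu\le q_*\le-c\mu .\]
For large $j$ we then have $-2\mu\le q<0$ at the maximum point. The term $-Pq$ in \eqref{Leuc} is again nonnegative, and $a^\top=a_0+O(\mu)$ as before. The rest of Step 2 and Step 3 are unchanged. We conclude that for every $\ve$ there is a uniform $r>0$ such that, on each set $M\cap\bar B_r(X_0)$, \eqref{flateq} holds with some orthonormal vectors $a_1,\dots,a_{n-k+1}$.

\textbf{The curvature estimate.} Cover $M$ by balls $B_{r/2}(X_\alpha)$ with $X_\alpha\in M$. In Lemma \ref{C2} take $\zeta\equiv1$, replace $V$ by $-v$, and let $w=(2|X|^2-|X-X_\alpha|^2)/r^2$. The bounds for $w$ are unchanged, and so is the bound $\sum_iF_iv_i^2\le CP$.

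The right hand sides of \eqref{Lb} and \eqref{Lb2} acquire the term $-P$. The lower bound for $\cL\Theta$ in \eqref{LTheta} acquires the term $-2P\Theta\ge-P/4$. Since $\cL(-v)\ge v_0P-C$, we fix $N$ with
\[Nv_0P-C_0\ka_1-\tfrac54P\ge2P,\]
and \eqref{mainineq} follows as before. Finally, the unit vector $a$ used for \eqref{key} now satisfies $\sum_{i\le k}\ip{\tau_i}a^2=1-\ip\nu a^2\ge1-\ve^2$. So \eqref{key} holds for $\ve\le1/2$. The treatment of the good and bad indices is the same, and we obtain $\ka_1\le C$. \qed

\begin{thebibliography}{99}
\bibitem{BS} R. Bartnik and L. Simon, \emph{Spacelike hypersurfaces with prescribed boundary values and mean curvature}, Comm. Math. Phys. 87 (1982).
\bibitem{Ba} P. Bayard, \emph{Entire spacelike hypersurfaces of prescribed scalar curvature in Minkowski space}, Calc. Var. PDE 26 (2006).
\bibitem{BaSc} P. Bayard and O. Schn\"urer, \emph{Entire spacelike hypersurfaces of constant Gau\ss\ curvature in Minkowski space}, J. Reine Angew. Math. 627 (2009).
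\bibitem{BaSe} P. Bayard and A. Seppi, \emph{Entire hypersurfaces of constant scalar curvature in Minkowski space}, arXiv:2408.10042.
\bibitem{BF} F. Bonsante and F. Fillastre, \emph{The equivariant Minkowski problem in Minkowski space}, Ann. Inst. Fourier 67 (2017).
\bibitem{BCD} S. Brendle, K. Choi and P. Daskalopoulos, \emph{Asymptotic behavior of flows by powers of the Gaussian curvature}, Acta Math. 219 (2017).
\bibitem{CNS5} L. Caffarelli, L. Nirenberg and J. Spruck, \emph{Nonlinear second-order elliptic equations V. The Dirichlet problem for Weingarten hypersurfaces}, Comm. Pure Appl. Math. 41 (1988).
\bibitem{CW} K.-S. Chou and X.-J. Wang, \emph{A variational theory of the Hessian equation}, Comm. Pure Appl. Math. 54 (2001).
\bibitem{GT} D. Gilbarg and N. Trudinger, \emph{Elliptic partial differential equations of second order}, Springer, 2001.
\bibitem{GJS} B. Guan, H. Jian and R. Schoen, \emph{Entire spacelike hypersurfaces of prescribed Gauss curvature in Minkowski space}, J. Reine Angew. Math. 595 (2006).
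\bibitem{GLL} P. Guan, J. Li and Y. Y. Li, \emph{Hypersurfaces of prescribed curvature measure}, Duke Math. J. 161 (2012).
\bibitem{GRW} P. Guan, C. Ren and Z. Wang, \emph{Global $C^2$ estimates for convex solutions of curvature equations}, Comm. Pure Appl. Math. 68 (2015).
\bibitem{HS} G. Huisken and C. Sinestrari, \emph{Convexity estimates for mean curvature flow and singularities of mean convex surfaces}, Acta Math. 183 (1999).
\bibitem{IL} H. Ishii and P.-L. Lions, \emph{Viscosity solutions of fully nonlinear second-order elliptic partial differential equations}, J. Differential Equations 83 (1990).
\bibitem{K} N. Korevaar, \emph{A priori interior gradient bounds for solutions to elliptic Weingarten equations}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 4 (1987).
\bibitem{Li} A.-M. Li, \emph{Spacelike hypersurfaces with constant Gauss--Kronecker curvature in the Minkowski space}, Arch. Math. 64 (1995).
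\bibitem{LT} M. Lin and N. Trudinger, \emph{On some inequalities for elementary symmetric functions}, Bull. Austral. Math. Soc. 50 (1994).
\bibitem{Lu} S. Lu, \emph{Curvature estimates for semi-convex solutions of Hessian equations in hyperbolic space}, arXiv:2302.12409.
\bibitem{RW1} C. Ren and Z. Wang, \emph{On the curvature estimates for Hessian equations}, Amer. J. Math. 141 (2019).
\bibitem{RW2} C. Ren and Z. Wang, \emph{The global curvature estimate for the $n-2$ Hessian equation}, Calc. Var. PDE 62 (2023).
\bibitem{RWX} C. Ren, Z. Wang and L. Xiao, \emph{The prescribed curvature problem for entire hypersurfaces in Minkowski space}, Anal. PDE 17 (2024), 1--40; arXiv:2007.04493.
\bibitem{T} A. Treibergs, \emph{Entire spacelike hypersurfaces of constant mean curvature in Minkowski space}, Invent. Math. 66 (1982).
\bibitem{U} J. Urbas, \emph{The Dirichlet problem for the equation of prescribed scalar curvature in Minkowski space}, Calc. Var. PDE 18 (2003).
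\bibitem{W} X.-J. Wang, \emph{The $k$-Hessian equation}, in Geometric analysis and PDEs, Lecture Notes in Math. 1977, Springer, 2009.
\bibitem{WX} Z. Wang and L. Xiao, \emph{Entire spacelike hypersurfaces with constant $\s_k$ curvature in Minkowski space}, Math. Ann. 382 (2022).
\bibitem{Yan} J. Yan, \emph{Global curvature estimates for $\s_k$ curvature equations with $k\ge n/2$}, arXiv:2608.25665.
\bibitem{Yang} F. Yang, \emph{Global curvature estimates for $k$-convex hypersurfaces}, arXiv:2609.15858.
\bibitem{Z} R. Zhang, \emph{$C^2$ estimates for $k$-Hessian equations and a rigidity theorem}, arXiv:2408.10781.
\end{thebibliography}
\end{document}
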